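# Ivanov's metaconjecture for cocompact graphs and the Brendle–Margalit conjecture on complexes of regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a connected graph of curves, arcs or subsurfaces on which the extended mapping class group acts cocompactly. We prove that every automorphism of Γ is a mapping class, modulo a normal subgroup with finite orbits, if and only if for each curve c the vertices crossing c span a connected subgraph. We deduce the conjecture of Brendle and Margalit that every connected complex of regions without holes or corks is rigid. We also deduce that every connected cocompact graph of curves is rigid, including the k-curve graph for every k.

## 1. Introduction

Let S be a connected orientable surface of genus g with p punctures, where 3g−3+p ≥ 2 and (g,p) ≠ (1,2). Let M = Mod^±(S). A *curve* is an isotopy class of essential non-peripheral simple closed curves. Two curves *cross* if i(a,b) > 0.

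By Ivanov, Korkmaz and Luo [Iv1, Ko, Lu], the curve graph C(S) has automorphism group M/Z(M). The centre Z(M) is trivial unless S is closed of genus two. Ivanov's metaconjecture [Iv2] predicts the same automorphism group for every sufficiently rich object naturally associated to S.

### Previous results

Many individual complexes are known to be rigid. The strongest general results that we know of are the following.

* Brendle and Margalit [BM, Theorem 1.7] proved rigidity for connected complexes of regions on closed surfaces without holes or corks, provided some vertex is *small*: it must fit in a one-holed subsurface of genus less than g/3. They conjectured that smallness is unnecessary [BM, Conjecture 1.9]. McLeay [Mc] treated punctured surfaces, also assuming smallness.
* The *k-curve graph* joins curves that intersect at most k times. Margalit asked whether it is rigid [Ma, Question 7.4(3)]. Agrawal, Aougab, Chandran, Loving, Oakley, Shapiro and Xiao [AAC] proved this for |χ(S)| ≥ k+512, and also treated k = 1. They proved Schmutz Schaller's conjecture on the systolic complex except on S_{0,5}, S_{1,2} and S_{1,3}.
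* Disarlo, Koberda and de la Nuez González [DKN] proved that cocompact graphs of curves and arcs are interpretable in the curve graph and are ω-stable. They gave a model-theoretic formulation of the metaconjecture and verified it under further hypotheses.

### New results

For a set B of curves, let B^⊥ be the set of curves that cross no member of B. The set B *fills* if B^⊥ is empty.

**Definition.** A *geometric graph* is a nonempty connected simple graph Γ, with vertex set V and an action of M, such that:

1. there are finitely many orbits of vertices and of edges;
2. there is an equivariant finite-to-one map v ↦ |v| from V to the nonempty finite sets of curves;
3. the Dehn twist T_c fixes v whenever c ∈ |v|^⊥.

This is a slight variant of the notion in [DKN]. Vertices may be curves, multicurves or markings. They may be subsurfaces, with |v| the set of boundary curves. They may be arc systems, with |v| the set of essential boundary curves of neighbourhoods of the individual arcs and their endpoints.

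We apply the words "cross" and "fill", and the symbol ⊥, to vertices and sets of vertices by way of |·|. Let Γ_c be the subgraph spanned by the vertices that cross the curve c.

**Theorem A.** *For a geometric graph Γ the following are equivalent.*

*(a) Γ_c is connected for every curve c.*

*(b) The pointwise stabiliser in Aut Γ of any finite filling set of vertices has finite orbits on V.*

*(c) There is a normal subgroup K of Aut Γ with finite orbits on V such that every automorphism has the form fψ, with f ∈ M and ψ ∈ K.*

*Any such K satisfies |ψv|^⊥ = |v|^⊥ for all ψ ∈ K and v ∈ V. In particular, if the vertices are multicurves (v = |v|), then M → Aut Γ is onto if and only if (a) holds.*

**Theorem B (the Brendle–Margalit conjecture).** *Let S be closed of genus g ≥ 3. If Γ is a connected complex of regions with no holes and no corks, then M → Aut Γ is an isomorphism.*

The terms are recalled in Section 8. In genus two, injectivity already fails for the curve complex.

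**Theorem C.** *Let Γ be a connected graph whose vertex set is a nonempty M-invariant set of curves. Suppose its edge set is M-invariant and adjacent curves have uniformly bounded intersection number. Then Aut Γ = M/Z(M).*

The k-curve graph contains C(S) as a spanning subgraph, so it is connected. Theorem C therefore shows that it is rigid for every k, with no relation between k and χ(S). Theorem C also settles Schmutz Schaller's conjecture on S_{0,5} and S_{1,3}, where the systolic complex is a connected graph of this kind. The surface S_{1,2} must be excluded, since its curve graph is not rigid [Lu].

### Method

Irmak [Ir], following Irmak and McCarthy [IM], proves rigidity of the arc complex by propagation. A codimension-one face lies in at most two triangulations. So a map that is known on one triangulation is forced on each flip of it, and hence everywhere.

Our key step resembles this principle: *one finite filling configuration determines every other vertex up to finitely many choices* (Proposition 5.1). Here "determines" refers to first-order algebraic closure. We show that propagation can stop only if some Γ_c is disconnected.

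Two ideas are borrowed. The model-theoretic viewpoint and ω-stability come from [DKN], although we include a short direct proof of the latter. The last step follows the strategy of Rafi and Schleimer [RS]: use connectivity to bound subsurface projections, then apply quasi-isometric rigidity of M.

## 2. Background

A *domain* Y is an isotopy class of connected essential subsurfaces other than pairs of pants. We allow annuli and S itself. We use the following notation.

* cur(Y) is the set of non-peripheral curves of Y. For an annulus it consists of the core.
* ∂Y is the set of boundary curves of Y.
* H(Y) is the group generated by the twists about the curves of cur(Y).

A curve or vertex *cuts* Y if it crosses a member of cur(Y). Thus H(Y) fixes every vertex that does not cut Y.

For vertices or finite sets of curves u, v that cut Y, let d_Y(u,v) be the diameter of the union of their subsurface projections to the curve graph C(Y). It satisfies the triangle inequality and is M-equivariant. Let i(u,v) be the largest intersection number between a curve of u and a curve of v.

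We use the following published results.

**(F1)** d_Y(a,b) is bounded above in terms of i(a,b), independently of Y [MM2].

**(F2)** Conversely, i(a,b) is bounded above in terms of the supremum of d_Y(a,b) over the domains cut by both curves. This follows from the Choi–Rafi formula [CR]; for curves see [Wa, Theorem 2.10].

**(F3)** There is ε > 0 such that each H(Y) contains an element f_Y with d_Y(a, f_Y^n a) ≥ ε|n| − 1/ε for all n and all a cutting Y. One takes a pseudo-Anosov map of Y or a twist [MM1, MM2].

**(F4)** The complement of any ball in C(S) is connected [RS, Proposition 4.1]. This rests on Gabai's theorem that the boundary of C(S) is connected.

**(F5)** Every self-quasi-isometry of M is within bounded distance of a left multiplication, with a bound depending only on the quasi-isometry constants [BKMM, Theorem 1.1].

We also use these elementary facts; see [FM].

* A finite filling set of curves has finite stabiliser. Only finitely many curves have intersection number at most n with it.
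* Tuples of curves of a given length with bounded pairwise intersection numbers form finitely many M-orbits.
* Curve stabilisers are finitely generated.
* For non-annular Y, the group H(Y) acts on C(Y) through the pure mapping class group, with finitely many orbits of vertices and edges.
* i(T_a^n b, y) ≥ |n| i(a,b) i(a,y) − i(b,y). In particular, a vertex that crosses a has an infinite T_a-orbit.

Increasing chains of essential subsurfaces stabilise. Hence the sets B^⊥ satisfy the **descending chain condition**, and every B has a finite subset with the same ⊥. If B is a multicurve, then B^⊥⊥ = B.

Call a set of vertices *bounded* if its curves form a bounded subset of C(S). A non-filling set is bounded, with diameter at most 2. The set V is unbounded by (F3), so it contains a finite filling set.

## 3. Bending the ultrapower

Fix a geometric graph Γ and a non-principal ultrafilter on ℕ. Write X* for the ultrapower of a set or structure X. Elements of X ⊂ X* are called *standard*, and standard elements of ℕ* are called *finite*. The notions above extend to ultrapowers, and first-order statements transfer by Łoś's theorem. An *internal domain* is an element of the ultrapower of the set of domains. For such Y we have H(Y) ⊂ M*.

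Formulas and types always refer to the language of graphs. The graph Γ is countable, and Γ* is an ℵ₁-saturated elementary extension of it.

The *algebraic closure* acl(A) is the union of the finite sets definable with parameters from A. Call A *closed* if acl(A) = A. We use four basic properties.

* acl(A) is closed.
* The union of a chain of closed sets is closed.
* The preimage of a closed set under an elementary embedding is closed.
* Each element of acl(A) has a finite orbit under the automorphisms that fix A pointwise.

It is convenient to enlarge V to the M-set

V̂ = V ⊔ {curves} ⊔ M.

Set |c| = {c} for a curve c. Set |m| = mB₀ for m ∈ M, where B₀ is a fixed finite filling set of curves. It remains true that H(Y) fixes every element that does not cut Y.

Let Y be an internal domain. On the elements of V̂* that cut Y, the relation "d_Y(u,v) is finite" is an equivalence relation. Call its classes *Y-galaxies*. The group H(Y) permutes them. From (F1) and cocompactness we get:

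**(G1)** Adjacent vertices of Γ* that both cut Y lie in the same Y-galaxy.

**(G2)** For each m ∈ M*, the elements of mV̂ that cut Y lie in a single Y-galaxy.

From (F2) we get:

**(G3)** If i(u,v) is infinite, then u and v lie in different Y-galaxies for some internal domain Y.

Let 𝒢 be a Y-galaxy and let h ∈ H(Y). The *bending of 𝒢 by h* is the permutation β of V̂* that equals h on 𝒢, equals h⁻¹ on h𝒢 if h𝒢 ≠ 𝒢, and is the identity elsewhere.

**Lemma 3.1.**

1. *β restricts to an automorphism of Γ\*.*
2. *β(mw) = β(m)w for all m ∈ M\* and all standard w ∈ V̂.*
3. *V\* ∖ 𝒢 is closed in Γ\*.*

*Proof.* Consider the union of any one Y-galaxy with the set of elements that do not cut Y. On this union, β agrees with a single element of H(Y). The same is true of β⁻¹. So (1) follows from (G1), and (2) follows from (G2).

For (3), let x ∈ 𝒢 be a vertex and let A ⊂ V* ∖ 𝒢 be finite. Choose an infinite ν ∈ ℕ*. By (F3), the galaxies f_Y^{jν}𝒢, for j = 1, 2, …, are distinct. All but finitely many of them avoid A. The corresponding bendings of 𝒢 fix A and send x to infinitely many different vertices. So x ∉ acl(A). ∎

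**Lemma 3.2.** *Assume (a). Let Y be an internal domain, and let N be the set of standard vertices that do not cut Y.*

1. *No element of N\* cuts Y.*
2. *For each m ∈ M\*, the vertices of mV that cut Y span a connected subgraph of Γ\*.*

*Proof.* Choose a finite F ⊂ N with F^⊥ = N^⊥. A standard domain cut by no vertex of F is cut by no vertex of N. Transferring this statement gives (1).

For (2), replace Y by m⁻¹Y to reduce to m = 1. Let u, v ∈ V cut Y. By Łoś's theorem, some standard domain W is cut by u and by v, and by no vertex of F.

Some c ∈ cur(W) crosses both u and v. For an annulus, take the core. Otherwise, take c far in C(W) from both projections. Then c ∈ F^⊥ = N^⊥. So the connected graph Γ_c contains u and v and avoids N. ∎

## 4. Stability

For graphs of curves and arcs, the next proposition is due to [DKN]. It does not assume (a).

**Proposition 4.1.** *The theory of Γ is ω-stable.*

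*Proof.* Let 𝔅 be the group generated by all bendings. Lemma 3.1(2) holds for all its elements. Write 𝔅_A for the pointwise stabiliser of A.

Call a set X ⊂ M* *tame* if, for every m ∈ M* and every countable A ⊂ M*, the set mX meets only countably many 𝔅_A-orbits.

It suffices to show that M* is tame. Indeed, every vertex of Γ* has the form mv with m ∈ M* and v ∈ V. By Lemma 3.1, tameness of M* then implies that the automorphisms of Γ* fixing a given countable set have countably many orbits on V*. By saturation, there are only countably many 1-types over any countable set.

*Closure properties.* Singletons are tame. Subsets, countable unions and left translates of tame sets are tame. By Lemma 3.1(2), so are right translates by standard elements.

For a finite set B of curves, let M_B be its pointwise stabiliser in M. We claim:

(∗) If X and M_B* are tame, then so is the product X·M_B*.

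Choose countably many representatives r of the 𝔅_A-orbits that meet mX. Let x ∈ X and k ∈ M_B*. Pick β ∈ 𝔅_A such that β(mx) is one of these representatives r. For b ∈ B we have

β(mxk)b = β(mxkb) = β(mxb) = rb.

So β(mxk) ∈ rM_B*. This proves (∗).

*Induction.* We prove that every M_B* is tame by induction on B^⊥, using the descending chain condition. The case B = ∅ gives the proposition.

If B fills, then M_B is finite. Otherwise we choose a domain W and a curve a as follows.

* Suppose the complement of the subsurface filled by B has a component W that is a non-annular domain. Take any a ∈ cur(W). A finite-index subgroup of M_B preserves W, and H(W) has finitely many orbits on cur(W).
* If there is no such component, then B^⊥ is a multicurve, and its twists generate a finite-index subgroup of M_B. Let W be the annulus about one of its curves. Let a cross that curve and no other curve of B^⊥.

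In both cases H(W) ⊂ M_B and (B ∪ {a})^⊥ ⊊ B^⊥. Moreover, M_B is covered by finitely many sets qH(W)q′M_{B∪{a}} with q, q′ ∈ M. By induction and (∗), it remains to show that H(W)* is tame.

Fix m and A, and put Y = mW. Then mH(W)* = H(Y)m. Suppose hm and h′m, with h, h′ ∈ H(Y), lie in Y-galaxies that avoid A. Bending the galaxy of hm by h′h⁻¹ fixes A and sends hm to h′m. So all such elements lie in one orbit.

Only countably many Y-galaxies meet A. Fix one of them, and an element r of mH(W)* in it. Every other such element has the form rk, where k ∈ H(W)* and d_W(B₀,kB₀) is finite. So it suffices to show that the set of these k is tame.

If W is an annulus, then k is a standard power of the twist by (F3), and the set is countable.

If W is not an annulus, there is a path a = b₀, …, b_ℓ = ka of finite length in C(W)*. In H(W), the stabiliser of any vertex of C(W) has finitely many orbits on the neighbours of that vertex. So we can successively write

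b_j = s₀ ⋯ s_{j−1} a_j,

where a₀ = a, each a_j ∈ cur(W) is standard, and s_j ∈ H(W)* fixes a_j. The standard curves a and a_ℓ lie in the same H(W)*-orbit. Hence a_ℓ = qa for some standard q ∈ H(W), and

k ∈ M_{B∪{a₀}}* ⋯ M_{B∪{a_{ℓ−1}}}* · q · M_{B∪{a}}*.

Each stabiliser in this product is tame by induction, so the product is tame by (∗). There are only countably many such products. ∎

We use stability only through definability of types [TZ, §8.3], in the following form.

**Corollary 4.2.** *Let Z ⊂ V be any subset, and let P ⊂ V be definable with parameters. Then there is a formula θ with parameters in Z such that θ(Γ) ∩ Z = P ∩ Z.*

## 5. Propagation

**Proposition 5.1.** *Assume (a). If F ⊂ V fills, then acl(F) = V.*

*Proof.* We may assume F is finite. Suppose x ∉ acl(F). By Zorn's lemma, there is a closed set Z ⊃ F that is maximal among the closed sets omitting x. Put U = V ∖ Z. Let ∂U be the set of vertices of Z adjacent to a vertex of U.

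**Step 1: U can be moved into a single galaxy while Z stays fixed.**

Every formula in the type of x over Z has infinitely many solutions. By saturation, this type is realised by some x′ ∈ V* ∖ V. Again by saturation, there is an elementary embedding κ: Γ → Γ* that fixes Z pointwise and sends x to x′.

For each n, only finitely many vertices have intersection number at most n with every member of F. So i(x′,v) is infinite for some v ∈ F. By (G3) and (G2), there are an internal domain Y and a Y-galaxy 𝒢 that contains x′ and contains no standard vertex.

By Lemma 3.1(3), the set κ⁻¹(V* ∖ 𝒢) is closed. It contains Z and omits x. By maximality it equals Z. Thus

κ(U) ⊂ 𝒢.  (5.1)

**Step 2: no vertex of U ∪ ∂U cuts Y.**

Let N be the set of standard vertices that do not cut Y. Let z ∈ ∂U. Then z = κ(z) is adjacent to a vertex of 𝒢, but z ∉ 𝒢. By (G1), z ∈ N.

Since F fills, some vertex of F ⊂ Z cuts Y. Suppose a vertex of U also cuts Y. Lemma 3.2(2) then gives a path in Γ from U to Z that avoids N. This is impossible, because the path must meet ∂U. Hence

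U ∪ ∂U ⊂ N.  (5.2)

**Step 3: near x, the sets U and ∂U are definable.**

Put U₀ = {x}. For r ≥ 1, let P_r be the set of vertices adjacent to a vertex of U_{r−1}, and put

U_r = P_r ∩ U,  D_r = P_r ∩ Z ⊂ ∂U.

We claim that D_r is definable over Z and that U_r is definable over Z ∪ {x}.

By induction, P_r is definable over Z ∪ {x}. Corollary 4.2 gives a formula θ_r over Z with θ_r(Γ) ∩ Z = D_r. By (5.2),

θ_r(Γ) ⊂ D_r ∪ U ⊂ N.

Suppose some u ∈ U satisfies θ_r. Since κ is elementary and fixes Z,

κ(u) ∈ θ_r(Γ*) = θ_r(Γ)* ⊂ N*.

By Lemma 3.2(1), κ(u) does not cut Y. This contradicts (5.1). So θ_r(Γ) = D_r. Since U_r = P_r ∖ D_r, the claim follows.

**Step 4: the contradiction.**

By connectedness and cocompactness, there is L ∈ ℕ such that every ball of radius L in Γ contains a finite filling set. Every such ball contains a vertex that cuts Y. By (5.2), that vertex lies outside U.

The following therefore hold for every r.

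(i) Every neighbour of a vertex of U_r lies in U_{r+1} ∪ D_{r+1}.

(ii) Every vertex of U_r is within distance L of D₁ ∪ ⋯ ∪ D_{r+L}.

For (ii), follow a path of length at most L until it first leaves U.

By Step 3, (i) and (ii) are first-order statements about x with parameters in Z. So they also hold for x′ in Γ*. There, D_r is replaced by D_r*, and U_r is replaced by the set U′_r defined by the same formula with x′ in place of x. In particular U′₀ = {x′}.

No vertex of D_r* ⊂ N* cuts Y. So by (i), a finite path that starts at x′, and all of whose vertices cut Y, stays in the union of the sets U′_r. By (ii), its endpoint is within distance L of a vertex that does not cut Y.

Choose m ∈ M* with x′ ∈ mV. By Lemma 3.2(2), every vertex of mV that cuts Y is the endpoint of such a path. Hence every vertex of mV is within distance L of a vertex that does not cut Y.

The vertices that do not cut Y have d_S-diameter at most 2, since their curves all miss a fixed curve of cur(Y). Adjacent vertices have uniformly bounded d_S-distance. So mV has finite d_S-diameter. This is false, because V is unbounded. ∎

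## 6. Proof of Theorem A

Write G = Aut Γ, and write G_F for the pointwise stabiliser of F. Proposition 5.1 gives **(a) ⇒ (b)**.

**Lemma 6.1.** *Assume (a). The G-orbit of any finite tuple of vertices is a finite union of M-orbits.*

*Proof.* Since |·| is finite-to-one, it suffices to show that for fixed u, v ∈ V, the numbers i(φu,φv) are bounded as φ ranges over G.

Suppose i(φ_n u, φ_n v) → ∞. The sequence (φ_n) defines an elementary embedding κ: Γ → Γ*. By (G3), κ(u) and κ(v) lie in different Y-galaxies 𝒢₁ and 𝒢₂ for some Y.

The sets κ⁻¹(V* ∖ 𝒢₁) and κ⁻¹(V* ∖ 𝒢₂) are closed proper subsets of V, and their union is V. By Proposition 5.1, neither fills. So both are bounded. This is impossible, since V is unbounded. ∎

**(a) ⇒ (c).** Fix a finite filling tuple F, and let X be its G-orbit. By (b), the stabiliser in G of each tuple of X has finite orbits on V. A non-filling tuple is fixed by a Dehn twist, which has an infinite orbit on V. So every tuple of X fills. Thus M acts on X with finite stabilisers. By Lemma 6.1, it has finitely many orbits.

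Choose a finite set E ⊂ X that meets every M-orbit and contains sF for each s in a finite generating set of M. Make X into a graph by joining φF to φF′ for all φ ∈ G and F′ ∈ E.

This graph is connected and G-invariant. The neighbours of F form finitely many G_F-orbits, so X is locally finite by (b). By the Švarc–Milnor lemma, m ↦ mF is a quasi-isometry from M to X.

The group G acts on X by isometries. By (F5), there is a constant D such that every φ ∈ G is within distance D on X of some f ∈ M.

Let K be the set of elements of G that move all points of X a bounded distance. It is a normal subgroup. With φ and f as above, f⁻¹φ ∈ K. It remains to show that K has finite orbits.

Let ψ ∈ K, and let f ∈ M be within distance D of ψ. Then f moves the points of X a bounded distance, so its conjugacy class in M is finite. Hence f commutes with a nonzero power of every Dehn twist, and so it fixes every curve. There are only finitely many such f.

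It follows that the orbit KF is finite. So K ∩ G_F has finite index in K, and K has finite orbits on V by (b).

**(c) ⇒ (b).** Let F be a finite filling tuple. If fψ fixes F, then f⁻¹F lies in the finite set KF. This leaves finitely many possibilities for f. So G_F v lies in finitely many translates of the finite set Kv.

**(b) ⇒ (a).** The graph Γ_c is nonempty, since V fills. Suppose it has two distinct components. Their complements cover V, so one of these complements is unbounded. Thus some component Ω avoids a finite filling set F.

The twist T_c permutes the components of Γ_c and fixes all other vertices. Define β_n to be T_c^n on Ω, to be T_c^{−n} on T_c^nΩ if this is a different component, and to be the identity elsewhere. This is an automorphism of Γ.

Either Ω is periodic under T_c, or its translates are pairwise disjoint. In both cases T_c^nΩ avoids F for infinitely many n. For these n, β_n fixes F. So the vertices of Ω have infinite G_F-orbits, and (b) fails.

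**The last assertions.** Let ψ ∈ K and c ∈ |v|^⊥. For all n,

T_c^n ψv = (T_c^n ψ T_c^{−n})v ∈ Kv.

This set is finite, so ψv does not cross c. Applying the same argument to ψ⁻¹ gives |ψv|^⊥ = |v|^⊥.

If the vertices are multicurves, taking ⊥ again gives ψv = v. So in that case (c) says exactly that M → G is onto. ∎

**Remark 6.2.** The kernel of M → Aut Γ preserves a finite filling set of curves, so it is a finite normal subgroup. As above, its elements fix every curve. Hence it lies in Z(M).

## 7. Verifying the criterion

**Lemma 7.1.** *In any geometric graph, each Γ_c has at most one unbounded component.*

*Proof.* Let a₁, …, a_t represent the M-orbits of curves, and let M_j be the stabiliser of a_j. There is a finite set R ⊂ M such that every curve disjoint from a_j has the form s r a_k, with s ∈ M_j and r ∈ R. Enlarge R so that it contains a generating set of each M_j.

Fix a vertex o. Choose a finite connected subgraph Q that contains o and Ro and meets every orbit of vertices. For a curve a = m a_j, put

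Γ[a] = m M_j Q.

These subgraphs are well defined and connected, and they cover V. There is a constant λ such that all curves of all vertices of Γ[a] lie within distance λ of a in C(S).

If b is disjoint from a = m a_j, write b = m s r a_k. Then the vertex msr·o lies in both Γ[a] and Γ[b].

By (F4), the union of the Γ[a] with d_S(a,c) ≥ λ+2 is therefore connected. This union lies in Γ_c, and its complement in V is bounded. ∎

For a domain Y, let Γ_Y be the subgraph spanned by the vertices that cut Y.

**Lemma 7.2.** *Suppose that each |v| is a multicurve and that (a) fails. Then there are a non-annular domain Y ≠ S and a bounded component Ω of Γ_Y such that, for every x ∈ Ω, the set |x| contains ∂Y and also a curve of cur(Y).*

*Proof.* By Lemma 7.1, some Γ_c has a bounded component. This graph is Γ_Y for the annulus Y about c. Among all domains Y for which Γ_Y has a bounded component, choose one with cur(Y)^⊥ minimal. Let Ω be such a component. Since Γ_S = Γ is connected and unbounded, Y ≠ S.

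Let x ∈ Ω. Suppose that some a ∈ |x|^⊥ crosses a curve e ∈ ∂Y. Then a crosses some y ∈ cur(Y). So cur(Y) ∪ {a} fills a domain Y′. A vertex cuts Y′ exactly when it cuts Y or crosses a.

The curve e shows that cur(Y′)^⊥ ⊊ cur(Y)^⊥. By minimality, the component of x in Γ_{Y′} is unbounded. So there are paths x = x₀, …, x_ℓ in Γ_{Y′} with d_S(x,x_ℓ) arbitrarily large.

Apply T_a^n to such a path.

* If x_j does not cross a, then it is fixed and it cuts Y.
* If x_j crosses a, then T_a^n x_j crosses y for all large n.

For large n we obtain a path in Γ_Y that starts at x. Its endpoint satisfies d_S(x, T_a^n x_ℓ) = d_S(x,x_ℓ). This contradicts the boundedness of Ω.

Hence ∂Y ⊂ |x|^⊥⊥ = |x|. Some curve of |x| cuts Y, and it does not cross ∂Y. So Y is non-annular, and that curve lies in cur(Y). ∎

**Proof of Theorem C.** The graph is geometric, with |v| = {v}. If (a) failed, Lemma 7.2 would give a vertex with at least two curves. So (a) holds, and M → Aut Γ is onto by Theorem A. The centre fixes every curve, so by Remark 6.2 the kernel is exactly Z(M). ∎

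## 8. Complexes of regions

Let S be closed of genus g ≥ 3. We recall the definitions from [BM].

A *region* is a compact connected proper subsurface with essential boundary, considered up to isotopy. Annuli and pairs of pants are allowed. A *complex of regions* is the flag complex on a nonempty M-invariant set of regions, in which distinct regions are adjacent when they have disjoint representatives. It has the same automorphisms as its 1-skeleton Γ.

* A vertex has a *hole* if one of its complementary regions contains no subsurface representing a vertex.
* An annular vertex is a *cork* if one of its complementary regions R is a vertex, and no proper non-peripheral subsurface of R is a vertex.

Let |v| be the set of boundary curves of v. A non-annular region v is a component of S ∖ |v| that is adjacent to every curve of |v|. So a connected complex of regions is a geometric graph, and each |v| is a multicurve.

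All nonseparating curves lie in one M-orbit. So either every nonseparating annulus is a vertex or none is.

**Lemma 8.1.** *A connected complex of regions without holes satisfies (a).*

*Proof.* Suppose not, and take Y and Ω from Lemma 7.2. Every vertex of Ω has at least two boundary curves. Let x ∈ Ω be represented by the region R, and choose b ∈ |x| ∩ cur(Y). View Y as a component of S ∖ ∂Y. Since ∂Y ⊂ |x|, the components of S ∖ |x| adjacent to b lie in Y. In particular R ⊂ Y.

We first observe:

(†) The annulus about b is not a vertex.

Indeed, it would be adjacent to x and would cut Y. It would then lie in Ω, although it has only one boundary curve.

If R lay on both sides of b, the annulus about b would be a hole of R, by (†). So the other side of b is a different component Q ⊂ Y of S ∖ |x|. It is a complementary region of R, and each of its boundary curves has R on the other side. Consequently, if Q has at least two boundary curves, all of them are nonseparating.

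Since there are no holes, Q contains a vertex z, and z is adjacent to x.

We claim that z cuts Y. If not, then |z| ⊂ ∂Y ⊂ |x|. So the curves of |z| are boundary curves of Q other than b. This forces z to be the annulus about a boundary curve e ≠ b of Q. Then e and b are both nonseparating, which contradicts (†).

Hence z ∈ Ω, and so ∂Y ⊂ |z|. Thus every curve of the nonempty set ∂Y is a boundary curve of Q. This has two consequences.

* The curve b is nonseparating. By (†), no nonseparating annulus is a vertex.
* Both sides of every curve of ∂Y lie in Y. So S ∖ ∂Y = Y is connected.

Now let w be a vertex that does not cut Y. Then |w| ⊂ ∂Y. So w is either a nonseparating annulus or the complement of a nonseparating multicurve. The first case is excluded. In the second case the complementary regions of w are nonseparating annuli, so w has a hole.

Therefore every vertex cuts Y, and Γ_Y = Γ. This graph has no bounded component, which is a contradiction. ∎

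**Proof of Theorem B.** The map M → Aut Γ is injective by Remark 6.2. By Lemma 8.1 and Theorem A, it suffices to show that the subgroup K is trivial.

Let ψ ∈ K. Since each |v| is a multicurve, |ψv| = |v| for all v. Suppose that x′ = ψx differs from x. The two vertices cannot both be annuli. After replacing ψ by ψ⁻¹ if necessary, we may assume that x is a non-annular region R.

The vertex x′ is either the annulus about the unique curve of |x|, or another component of S ∖ |x|. In both cases it can be made disjoint from R.

*Claim: the only vertices contained in R are R itself and peripheral annuli.*

Any other vertex z ⊂ R has a boundary curve that is non-peripheral in R. It is adjacent to x′, so ψ⁻¹z is adjacent to x. But |ψ⁻¹z| = |z| contains a curve that cannot be made disjoint from R. This proves the claim.

If x′ is an annulus, the claim says that x′ is a cork. So x′ is a non-annular region R′. Each curve of |x| has R on one side and R′ on the other, so S = R ∪ R′. By symmetry, the claim also holds for R′.

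The graph Γ is connected and infinite, so x or x′ has a neighbour outside {x,x′}. By the claim, this neighbour is the annulus about some curve e ∈ |x|. If |x| = {e}, this annulus is a cork. So |x| has at least two curves. Then e is nonseparating, and every nonseparating annulus is a vertex.

Since g ≥ 3, one of R and R′ is not a pair of pants, say R. Then R contains a non-peripheral curve that is nonseparating in S. This is clear if R has positive genus. If R is planar, any non-peripheral curve will do, because R′ joins its two sides.

The annulus about this curve is a vertex, which contradicts the claim. So K is trivial. ∎

## References

Statement numbers refer to the arXiv versions where these are listed.

[AAC] S. Agrawal, T. Aougab, Y. Chandran, M. Loving, J. R. Oakley, R. Shapiro, Y. Xiao, *Automorphisms of the k-curve graph*, Michigan Math. J.; arXiv:1912.07666.

[BKMM] J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, *Geometry and rigidity of mapping class groups*, Geom. Topol. 16 (2012); arXiv:0801.2006.

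[BM] T. Brendle, D. Margalit, *Normal subgroups of mapping class groups and the metaconjecture of Ivanov*, J. Amer. Math. Soc. 32 (2019); arXiv:1710.08929.

[CR] Y.-E. Choi, K. Rafi, *Comparison between Teichmüller and Lipschitz metrics*, J. London Math. Soc. 76 (2007).

[DKN] V. Disarlo, T. Koberda, J. de la Nuez González, *The model theory of the curve graph*, arXiv:2008.10490.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[Ir] E. Irmak, *Injective simplicial maps of the arc complex on nonorientable surfaces*, arXiv:0803.0498.

[IM] E. Irmak, J. McCarthy, *Injective simplicial maps of the arc complex*, Turkish J. Math. 34 (2010).

[Iv1] N. Ivanov, *Automorphisms of complexes of curves and of Teichmüller spaces*, Internat. Math. Res. Notices (1997).

[Iv2] N. Ivanov, *Fifteen problems about the mapping class groups*, Proc. Sympos. Pure Math. 74 (2006).

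[Ko] M. Korkmaz, *Automorphisms of complexes of curves on punctured spheres and on punctured tori*, Topology Appl. 95 (1999).

[Lu] F. Luo, *Automorphisms of the complex of curves*, Topology 39 (2000).

[Ma] D. Margalit, *Problems, questions, and conjectures about mapping class groups*, arXiv:1806.08773.

[Mc] A. McLeay, *Geometric normal subgroups in mapping class groups of punctured surfaces*, arXiv:1810.00742.

[MM1] H. Masur, Y. Minsky, *Geometry of the complex of curves I*, Invent. Math. 138 (1999).

[MM2] H. Masur, Y. Minsky, *Geometry of the complex of curves II*, Geom. Funct. Anal. 10 (2000).

[RS] K. Rafi, S. Schleimer, *Curve complexes are rigid*, Duke Math. J. 158 (2011); arXiv:0710.3794.

[TZ] K. Tent, M. Ziegler, *A Course in Model Theory*, Cambridge University Press, 2012.

[Wa] Y. Watanabe, *Intersection numbers in the curve graph with a uniform constant*, Topology Appl. 204 (2016); arXiv:1502.06367.
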